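\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\uc}{\mathbb{S}^1}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\0}{\emptyset}
\newcommand{\e}{\varepsilon}
\newcommand{\da}{\delta}
\newcommand{\iy}{\infty}
\newcommand{\bd}{\mathrm{Bd}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\ind}[2]{\mathrm{Ind}(#1,#2)}
\newcommand{\hX}{\widehat{X}}
\newcommand{\p}{\mathcal{P}}

\begin{document}


\title[Fixed points and area]{Fixed points of plane maps which do not increase area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a continuous map of the plane and let $X$ be a non-separating
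continuum with $f(X)\subset X$. We prove that $f$ has a fixed point in $X$ if
it does not increase area near $X$. Nothing is assumed about injectivity,
openness or orientation; for example, every Lipschitz map with
$|\det Df|\le 1$ qualifies. Invariance of $X$ can be replaced by boundary
conditions. For the same maps we prove the Lefschetz theorem on
one-dimensional plane continua with finitely many complementary domains, where
it fails for general plane homeomorphisms. For arbitrary maps we show that a
counterexample to the plane fixed point problem must have a two-dimensional
unstable set.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\C$ is the plane and a \emph{map} is a continuous function. A
continuum $X\subset\C$ is \emph{non-separating} if $\C\sm X$ is connected, and
\emph{invariant} under $f$ if $f(X)\subset X$. The following question of
Sternbach (Problem 107 of the Scottish Book, see also \cite{bing69}) is still
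open \cite{dsz26}.

\begin{prob}\label{fpt}
Must a map $f:\C\to\C$ have a fixed point in each invariant non-separating
continuum?
\end{prob}

Partial answers restrict either the continuum or the map. As to the continuum,
Bell \cite{bell67}, Sieklucki \cite{siek68} and Iliadis \cite{ilia70} showed
that the boundary of a counterexample contains an invariant indecomposable
continuum. Hagopian \cite{hago71} settled the arcwise connected case and Minc
\cite{minc90} the weakly chainable case. Outside the plane there are tree-like
continua without the fixed point property \cite{bella80}.

For arbitrary non-separating continua the answer is affirmative if $f$ is an
orientation preserving homeomorphism (Cartwright and Littlewood \cite{cl51}),
any homeomorphism (Bell \cite{bell78}), or a positively oriented map
\cite{fmot08,bfmot13}; the last class includes holomorphic maps. There are
partial results for branched coverings of degree $-2$ \cite{bo09}. Blokh and
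Oversteegen \cite{bo08} showed that for positively oriented maps invariance can
be replaced by boundary conditions. In all these theorems the map has one
orientation throughout the plane. A single fold, such as
$(x,y)\mapsto(x,|y|)$, puts it outside their scope.

Our aim is to replace orientation by area. We prove that \emph{a map which does
not increase area near a non-separating continuum $X$ has a fixed point in $X$,
provided that $X$ is invariant or satisfies the boundary conditions of
\cite{bo08}} (Theorem~\ref{main}). Area can be replaced by any finite measure
which is positive on open sets. Thus Problem~\ref{fpt} has an affirmative
answer for all conservative and all dissipative maps, with arbitrary folds. We
do not solve the problem for general maps.

Area has been used in this subject for homeomorphisms, in \cite{cl51} and later
in \cite{math81}. The reasoning there is as follows. A counterexample has a
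\emph{channel}, a complementary strip which penetrates arbitrarily far between
the strands of $X$. The homeomorphism, or an iterate of it, maps a part of the
channel over a strictly larger part, and this increases area. Channels exist
for arbitrary maps as well \cite{bfmot13}, but the second step fails. The image
of a crosscut may now cross $X$ many times, the image of one part of the
channel need not contain another part, and information about $f$ does not pass
to its iterates. We argue differently. We enclose the continuum in a thin open
set which is mapped into itself, and compute the index in a covering space of
that set.

The two steps are Theorem~\ref{index}, which is purely topological, and
Theorem~\ref{trap}, which uses the measure. Theorem~\ref{reduce} extends the
existence of an invariant boundary continuum from
\cite{bell67,siek68,ilia70} to non-invariant continua and arbitrary maps.
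Lifting to a covering space was used for a related purpose by Brown
\cite{brow77}, and the radial projection in Theorem~\ref{trap} is borrowed from
Federer and Fleming \cite{ff60}. In Section~\ref{appl} we obtain criteria in
terms of the Jacobian, a Lefschetz theorem for plane continua, and a
restriction on every possible counterexample to Problem~\ref{fpt}.

\section{Preliminaries}\label{prel}

For a compact set $K\subset\C$ let $U_\iy(K)$ be the unbounded component of
$\C\sm K$, and let $T(K)=\C\sm U_\iy(K)$ be its \emph{topological hull}. If $Y$
is a non-degenerate continuum, take a conformal map
$\varphi:\{|\zeta|>1\}\to U_\iy(Y)$ with $\varphi(\iy)=\iy$. Put
$h_Y=\log|\varphi^{-1}|$ on $U_\iy(Y)$ and $h_Y=0$ on $T(Y)$. This function is
continuous. The simple closed curves $\{h_Y=c\}$, $c>0$, are the \emph{level
curves} of $Y$. As $c\to0$, the \emph{collars} $\{0<h_Y\le c\}$ eventually lie
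in any given neighborhood of $Y$, and the disks $\{h_Y\le c\}$ shrink to
$T(Y)$.

If $f$ has no fixed points on a positively oriented simple closed curve $S$,
the \emph{index} $\ind{f}{S}$ is the winding number of $f(z)-z$ about $0$ as
$z$ runs along $S$. We use the following classical fact.

\begin{thm}\label{basic}
If $f$ is defined on $T(S)$ and $\ind{f}{S}\ne0$, then $f$ has a fixed point in
$T(S)$.
\end{thm}

\begin{defn}
Let $f:\C\to\C$ have no fixed points in the non-degenerate continuum $Y$. Then
its index is the same on all level curves sufficiently close to $Y$. We call
this number the \emph{outer index} $\ind{f}{Y}$.
\end{defn}

By Theorem~\ref{basic} and compactness, $\ind{f}{Y}\ne0$ implies that $f$ has a
fixed point in $T(Y)$.

An \emph{argument} of a non-vanishing map $u$ into $\C$ is a real valued map
$\theta$ with $u=|u|e^{i\theta}$. On a connected set it is unique up to a
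constant in $2\pi\zed$. If $u$ is defined near a compact set, an argument on
that set extends to a neighborhood. Every non-vanishing map on a non-separating
continuum has an argument. If $E$ is compact and $z\in U_\iy(E)$, then
$y\mapsto y-z$ has an argument on $E$, and locally it can be chosen to depend
continuously on $z$.

The next lemma expresses the principle behind Bell's formula for the index
\cite{bfmot13} in the case when all variations vanish.

\begin{lem}\label{wind}
Let $\gamma,\eta:\uc\to\C$ be closed curves and let $y_0\in\C$. Suppose that
$\uc$ is divided into finitely many closed arcs $J$, and that for each of them
$E_J$ is a continuum containing $\eta(J)\cup\{y_0\}$. Put
$E_t=\bigcup_{J\ni t}E_J$. If $\gamma(t)\in U_\iy(E_t)$ for all $t$, then
$\eta-\gamma$ and $y_0-\gamma$ have the same winding number about $0$.
\end{lem}

\begin{proof}
Take an argument of $y\mapsto y-\gamma(t)$ on the continuum $E_t$, and let
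$a(t)$ be its value at $\eta(t)$ minus its value at $y_0$. This does not depend
on the choice of the argument. For $s$ near $t$ we have $E_s\subset E_t$, so
$a$ is continuous. Hence $a$ is an argument of $(\eta-\gamma)/(y_0-\gamma)$ on
all of $\uc$.
\end{proof}

We also need a standard fact about surfaces.

\begin{lem}\label{core}
Let $W$ be a connected orientable surface without boundary, and let $B$ be a
compact connected subsurface such that $\pi_1(B)\to\pi_1(W)$ is onto. Then the
closure of each component of $W\sm B$ is a disk or a half-open annulus,
attached to $B$ along one circle.
\end{lem}

\begin{proof}
Let $A$ be such a closure. If it had two boundary circles, some loop would
cross one of them exactly once, and would not be homotopic into $B$. So $A$ has
one boundary circle $c$. Let $A'=\ol{W\sm A}$. If $c$ is null-homotopic, then
$A$ or $A'$ is a disk. In the latter case $W$ is simply connected and the claim
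is clear. If $c$ is not null-homotopic, then $\pi_1(W)$ is the product of
$\pi_1(A)$ and $\pi_1(A')$ amalgamated over $\pi_1(c)$, and it equals its
second factor. Thus $\pi_1(A)=\pi_1(c)$, and $A$ is a half-open annulus.
\end{proof}

Finally we define the class of maps to be studied.

\begin{defn}\label{meas}
A map $f:\C\to\C$ \emph{does not increase a measure near} a compact set $X$ if
there are an open set $V\supset X$ and a finite Borel measure $\mu$ on $\C$,
positive on non-empty open sets, such that $\mu(f(E))\le\mu(E)$ for all compact
sets $E\subset V$.
\end{defn}

Area is a special case, since we may take $V$ bounded and alter the area far
away. Each open subset of $V$ is an increasing union of compact sets. Hence the
inequality holds for open sets, and therefore for the outer measure $\mu^*$ of
arbitrary subsets of $V$. Note that the condition concerns images and not
preimages, and that it is preserved by topological conjugacy.

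\section{Main results}

\subsection{Thinly trapped continua}

In this subsection no measure is involved. We show that an invariant continuum
with thin invariant neighborhoods has the same outer index as an invariant
circle. For later use we allow small perturbations of the map.

\begin{defn}\label{thin}
An invariant continuum $Y$ of $f$ is \emph{thinly trapped} if there is an open
set $V\supset Y$ with the following property. For each $\da>0$ there are an
open set $N\supset Y$ and a map $g:N\cap V\to N$ such that
\begin{enumerate}
\item $N$ contains no open disk of radius $\da$;
\item $|g-f|<\da$ on $N\cap V$, and $g=f$ on a neighborhood of $Y$.
\end{enumerate}
\end{defn}

Let us explain how the set $N$ will be used. By Lemma~\ref{wind} we would like
to surround $Y$ by a curve each point of which has a short path to $Y$ and a
short path leading away from $Y$ for good. In the plane this is prevented by
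channels. Inside $N$ every point is close to the boundary, but $N$ may contain
short bridges between strands which are far apart along $Y$. We remove the
bridges by passing to a covering space. There the required curve runs along the
points which are equally distant from $Y$ and from the ideal boundary. The
invariance of $N$ is what allows us to lift the map.

\begin{thm}\label{index}
Let $Y$ be a thinly trapped invariant continuum of a map $f$. If $f$ has no
fixed points in $Y$, then $\ind{f}{Y}=1$. In any case $f$ has a fixed point in
$T(Y)$.
\end{thm}

\begin{proof}
Assume that $f$ has no fixed points in $Y$, and let $V$ be as in
Definition~\ref{thin}. Choose $\e>0$ so that the closed $\e$-neighborhood
$V_\e$ of $Y$ lies in $V$ and $|f(z)-z|>\e$ on $V_\e$. Choose $0<\da<\e/4$ so
that $|f(z)-f(z')|<\e/2$ whenever $z,z'\in V_\e$ and $|z-z'|\le3\da$. Take $N$
and $g$ for this $\da$. Then
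\begin{equation}\label{far}
|g(z')-z|>\da\quad\text{if } z,z'\in N\cap V_\e \text{ and } |z-z'|\le3\da.
\end{equation}

The complement of $N$ in the sphere meets only finitely many complementary
domains of $Y$. In each of them choose an open Jordan disk which contains the
corresponding part of the complement of $N$ and has its closure in that domain.
Removing these disks from the sphere we obtain a compact connected surface
$B\subset N$ with $Y\subset\Int(B)$. Exactly one boundary circle $c$ of $B$
lies in $\Omega=U_\iy(Y)$.

Let $\pi:W\to N$ be the connected covering of the component of $N$ containing
$Y$ which corresponds to the image of $\pi_1(B)$. The surface $B$ lifts
homeomorphically to $W$, and Lemma~\ref{core} applies to this lift. The piece
attached along $c$ is not a disk. Indeed, otherwise its projection would be a
compact set with boundary in $c$ containing points outside $c$. We can
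therefore identify $W$ with a plane domain in such a way that $\pi$ is the
identity on $B$ and the piece attached along $c$ is the entire exterior of $c$.
From now on we do so. In particular, $\ol{\Omega}\subset W$.

Let $d$ be the path metric on $W$ obtained by lifting Euclidean length by
$\pi$. Let $r(z)$ be the Euclidean distance from $\pi(z)$ to $\C\sm N$. Then
$0<r<\da$, the function $r$ is $1$-Lipschitz for $d$, and $\pi$ maps the open
$d$-ball of radius $r(z)$ about $z$ isometrically onto a round disk. Put
\[
C_0=\{z\in W: d(z,Y)<r(z)\},
\]
and let $C$ be the closure of $C_0$ in $W$.

\smallskip
\noindent\textbf{Claim 1.} \emph{Each $z\in\Omega\sm C_0$ is the initial point
of an unbounded path in $\Omega$ of $d$-length less than $\da$.}

\noindent\emph{Proof of Claim 1.} Let $p$ be a point of $\C\sm N$ nearest to
$\pi(z)$, and lift the half-open segment $[\pi(z),p)$ starting at $z$. All
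points of the lift are at distance less than $r(z)\le d(z,Y)$ from $z$. Thus
the lift misses $Y$ and stays in $\Omega$. It leaves every compact subset of
$W$, and $\ol\Omega\subset W$, so it is unbounded. \qed

\smallskip
\noindent\textbf{Claim 2.} \emph{Each point of $C_0$ is joined to $Y$ by a path
in $C_0$ of $d$-length less than $\da$, and $C$ is a continuum.}

\noindent\emph{Proof of Claim 2.} Let $z\in C_0$, and choose $y\in Y$ with
$d(z,y)<r(z)$. Join $z$ to $y$ by a lifted straight segment. Its point $w$ at
distance $s$ from $z$ satisfies $d(w,Y)\le d(z,y)-s<r(z)-s\le r(w)$. This
proves the first statement and shows that $C$ is connected.

Let $a$ be the minimum of $r$ on $Y$. For $w\in C_0$ we have
$r(w)\ge a-d(w,Y)>a-r(w)$, so $r\ge a/2$ on $C$. The closed
$a/4$-neighborhood of a compact subset of $C$ is compact, because closed balls
of radius $3a/8$ centered in $C$ are compact. By the first statement, finitely
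many such enlargements within $C$, starting from $Y$, exhaust $C$. \qed

\smallskip
Choose a level curve $S_1$ of $C$ so close to $C$ that $d(z,Y)<2\da$ on $S_1$.
Let $A$ be the part of $\Omega$ inside $S_1$; it is an open annulus. A point of
$A$ either lies in $C_0$ or, by Claim 1, is joined to $S_1$ by a path of
$d$-length less than $\da$. Hence $d(z,Y)<3\da$ on $A$, and
$\pi(A)\subset N\cap V_\e$.

On a sufficiently thin collar of $Y$ we have $\pi(z)=z$, $g=f$ and
$f(z)\in B$. So on this collar $f$ is a lift of $g\circ\pi$. The collar is a
deformation retract of $A$, and therefore the lift extends over $A$. We obtain
a map
\[
G:A\cup Y\to W,\qquad \pi\circ G=g\circ\pi,
\]
which equals $f$ on $Y$ and on the collar. By \eqref{far} it has no fixed
points. Consequently $\ind{f}{Y}=\ind{G}{S}$ for every simple closed curve
$S\subset A$ which surrounds $Y$.

Choose $0<\da'<\da$ so that the $\da'$-neighborhood of $C$ for the metric $d$
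lies inside $S_1$. Let $S$ be a level curve of $C$ in this neighborhood, and
let $\gamma:\uc\to S$ be a positive parameterization. By Claim 2, each point of
$S$ is joined to $Y$ by a path inside $S_1$ of $d$-length less than $2\da$.
Stopping at the first point of $Y$, we get such a path in $A\cup Y$. Divide
$\uc$ into closed arcs $J$ such that $\gamma(J)$ has $d$-diameter less than
$\da$. Let $P_J$ be the union of $\gamma(J)$ and one of these paths starting on
$\gamma(J)$. The set $E_J=Y\cup G(P_J)$ is a continuum, since $P_J$ meets $Y$
and $G(Y)\subset Y$.

Fix $t\in\uc$, and consider the unbounded path from $\gamma(t)$ given by
Claim 1. It misses $Y$, and its projection stays within $\da$ of
$z=\pi(\gamma(t))$. If $t\in J$, then $\pi(P_J)$ lies within $3\da$ of $z$. By
\eqref{far}, the set $\pi(G(P_J))=g(\pi(P_J))$ is farther than $\da$ from $z$.
So the path misses $E_J$ for every $J\ni t$. Lemma~\ref{wind}, with
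$\eta=G\circ\gamma$ and any $y_0\in Y$, now gives $\ind{G}{S}=1$. The last
statement of the theorem follows from Theorem~\ref{basic}.
\end{proof}

\subsection{Maps which do not increase a measure}

If $f$ contracts area by a definite factor, the forward orbit of a small
neighborhood of $Y$ has small area. If $f$ only preserves area, this orbit can
be large. However, the set of points at which orbits \emph{first leave} a given
compact set is small, because points with different exit times are distinct.
After its first exit we push an orbit to the lines of a fine grid. From then on
it moves in a set of measure zero.

\begin{thm}\label{trap}
Let $Y$ be a nowhere dense invariant continuum of $f$. If $f$ does not increase
a measure near $Y$, then $Y$ is thinly trapped.
\end{thm}

\begin{proof}
Let $\mu$ be the measure. Choose a compact set $V_0$, contained in the open set
of Definition~\ref{meas}, and an open set $V$ with
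$Y\subset V\subset\ol V\subset\Int(V_0)$. Fix $\da>0$. Take a grid of closed
squares so fine that
\begin{enumerate}
\item each open disk of radius $\da$ contains a square disjoint from $Y$;
\item each square which meets $V$ lies in $V_0$, and its $f$-image has diameter
less than $\da$.
\end{enumerate}
The first requirement can be met because $Y$ is compact and nowhere dense. Only
countably many horizontal and vertical lines have positive measure. So we can
place the grid in such a way that the union $\Sigma$ of its lines has measure
zero. Let $D$ be the union of the squares which meet $Y$. It is a neighborhood
of $Y$. Put $K=(D\cup\Sigma)\cap V_0$.

For $E\subset\C$ let $E^+$ be the smallest set containing $E$ with
$f(E^+\cap K)\subset E^+$. It consists of the orbits of the points of $E$, up
to and including their first point outside $K$. Thus
$(E\cup F)^+=E^+\cup F^+$, and $E^+$ is $\sigma$-compact if $E$ is. Let $A_n$,
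$n\ge0$, be the set of points whose orbits first leave $K$ at time $n$. These
are disjoint Borel sets, and $E^+\sm K=\bigcup_n f^n(E\cap A_n)$. Hence for
every Borel set $E$
\begin{equation}\label{exit}
\mu^*(E^+\sm K)\le\sum_{n\ge0}\mu(E\cap A_n)\le\mu(E).
\end{equation}

Let $R$ be a large open square with boundary in $\Sigma$ which contains
$V_0\cup f(V_0)$. Let $m>0$ be the least measure of the interior of a grid
square contained in $\ol R$. We define $\sigma$-compact sets $F_j=F_j^+$ and
open sets $N_j$ by induction. Put $F_0=Y\cup\Sigma^+$. Since $Y$ is invariant,
$F_0^+=F_0$, and $\mu(F_0\sm K)=0$ by \eqref{exit}. Given $F_j$, use the
regularity of $\mu$ to find an open set $N_j\supset F_j$ with
$\mu(N_j\sm F_j)<2^{-j-2}m$. Put
\[
F_{j+1}=N_j^+=F_j\cup(N_j\sm F_j)^+.
\]
The set $N'=\bigcup_j N_j=\bigcup_j F_j$ is open and contains $Y\cup\Sigma$. It
satisfies $f(N'\cap K)\subset N'$, and $\mu(N'\sm K)<m$ by \eqref{exit}.

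Let $N=N'\cap R$. If a grid square $Q\subset\ol R$ misses $Y$, then its
interior misses $K$, and so it contains a point $p_Q\notin N$. By (1), the set
$N$ contains no open disk of radius $\da$. Define $\rho:N\to D\cup\Sigma$ to be
the identity on $N\cap D$, and the radial projection from $p_Q$ to the boundary
of $Q$ on each of the remaining sets $N\cap Q$. This function is continuous and
keeps each point in its square.

If $z\in N\cap V$, then $\rho(z)\in V_0$ by (2), and either $\rho(z)=z\in D$ or
$\rho(z)\in\Sigma$. In both cases $\rho(z)\in N'\cap K$, and so
$f(\rho(z))\in N'\cap R=N$. Thus $g=f\circ\rho$ maps $N\cap V$ into $N$. It
equals $f$ near $Y$, and $|g-f|<\da$ by (2).
\end{proof}

\subsection{Non-invariant continua}

It remains to produce a nowhere dense invariant continuum. We do this for
arbitrary maps under the boundary conditions of \cite[Section 3.2]{bo08}. There
the map is required to be positively oriented, and we drop this requirement.

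\begin{defn}\label{scr}
A map $f$ \emph{strongly scrambles the boundary} of a non-separating continuum
$X$ if there are $n\ge0$ pairwise disjoint non-separating continua $Z_i$ such
that
\begin{enumerate}
\item $f(X)\subset X\cup Z_1\cup\dots\cup Z_n$;
\item each $K_i=Z_i\cap X$ is a non-separating continuum;
\item for each $i$, either $f(K_i)\subset K_i$ or $f(K_i)\cap Z_i=\0$.
\end{enumerate}
\end{defn}

Invariant continua are the case $n=0$, and in that case the next theorem is
essentially due to Bell, Sieklucki and Iliadis \cite{bell67,siek68,ilia70}. The
idea of the proof is theirs. If there are no fixed points, two ways of
measuring angles must disagree along a channel, and the limit set of the
channel is invariant. To deal with the sets $Z_i$ we treat $f$ as a multivalued
map which sends each point of $Z_i$ to the whole continuum $f(K_i)$.

\begin{thm}\label{reduce}
Let $X$ be a non-separating continuum and let $f:\C\to\C$ be a map without
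fixed points in $X$.
\begin{enumerate}
\item If $f(\bd(X))\subset X$, then $\bd(X)$ contains an invariant continuum.
\item If $f$ strongly scrambles the boundary of $X$, then $X$ contains a
nowhere dense invariant continuum.
\end{enumerate}
\end{thm}

\begin{proof}
If $f(K_i)\subset K_i$ for some $i$, then (2) follows from (1) applied to
$K_i$. So we may assume that $f(K_i)\cap Z_i=\0$ for all $i$. We discard the
sets $Z_i$ which lie in $X$, and treat both statements together, with $n=0$ in
the first one. Put $\hX=X\cup\bigcup Z_i$. By Janiszewski's theorem, $X$
together with any collection of the $Z_i$ forms a non-separating continuum. We
will use only that $f(\bd(X))$ and the sets $f(K_i)$ lie in $\hX$. Write
$\Omega=\C\sm\hX$ and $h=h_{\hX}$.

Consider the compact set
\[
\p=\{(x,f(x)):x\in X\}\cup\bigcup_i\bigl(Z_i\times f(K_i)\bigr).
\]
The function $y-x$ does not vanish on $\p$. It has an argument on the graph of
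$f|_X$, since $X$ is non-separating. The set $f(K_i)$ lies in the
non-separating continuum $X\cup\bigcup_{j\ne i}Z_j$, which does not contain
$Z_i$. Hence $Z_i$ and $T(f(K_i))$ are disjoint, and they lie in disjoint
Jordan disks. So $y-x$ has an argument on $Z_i\times f(K_i)$ as well. These
products are pairwise disjoint, and each meets the graph in a connected set.
Therefore $y-x$ has an argument $\theta(x,y)$ on $\p$, and on an open
neighborhood $\mathcal O$ of $\p$.

For $z\in\Omega$ let $\p(z)$ be the set of all $y$ such that $(x,y)\in\p$ for
some point $x$ of $\hX$ nearest to $z$. This is a non-empty compact subset of
$\hX$ which depends upper semicontinuously on $z$. Fix $c>0$ so small that
$\{z\}\times\p(z)\subset\mathcal O$ on the collar $\{0<h\le c\}$. For $z$ in
this collar let $\Theta_z$ be an argument of $y\mapsto y-z$ on $\hX$. The
difference
\[
\nu_z(y)=\Theta_z(y)-\theta(z,y)
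\]
takes values in $2\pi\zed$ wherever it is defined. Call $z$ \emph{regular} if
$\nu_z$ is constant on $\p(z)$. For regular $z$ we normalize $\Theta_z$ so that
this constant is $0$. By upper semicontinuity, regular points form an open
subset of the collar, and the normalized $\Theta_z$ depends continuously on $z$
there.

Fix $y_0\in\hX$. On the regular set, $\Theta_z(y_0)$ is an argument of $y_0-z$.
Hence no closed curve of regular points winds around $\hX$. A closed subset of
a closed annulus which meets every essential closed curve contains a continuum
joining the two boundary circles. So for each integer $k>1/c$ there is a
continuum $L_k\subset\{1/k\le h\le c\}$ of irregular points which meets both
$\{h=c\}$ and $\{h=1/k\}$.

\smallskip
\noindent\textbf{Claim.} \emph{Suppose that irregular points $w_k$ converge to
$y\in\hX$. Then $y\in\bd(X)$, and there are segments $I_k$ shrinking to $f(y)$
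such that, for large $k$, every unbounded connected subset of $\Omega$
containing $w_k$ meets $I_k$.}

\noindent\emph{Proof of Claim.} The points of $\hX$ nearest to $w_k$ converge
to $y$. If $y\in Z_i$, then for large $k$ the function $\nu_{w_k}$ is defined
on the continuum $f(K_i)$, and so is constant on it. If $y\in Z_i\sm X$, then
$\p(w_k)=f(K_i)$ for large $k$, and $w_k$ would be regular. Thus $y\in X$, and
hence $y\in\bd(X)$.

Choose $u_k,u_k'\in\p(w_k)$ at which $\nu_{w_k}$ takes different values. For
large $k$ each of these points is either the image of a nearest point, or lies
in a set $f(K_i)$ with $y\in K_i$. In the latter case replace it by $f(y)$,
which does not change the value of $\nu_{w_k}$. Now both sequences converge to
$f(y)$. Let $I_k=[u_k,u_k']$; for large $k$ we have
$\{w_k\}\times I_k\subset\mathcal O$. If $w_k\in U_\iy(\hX\cup I_k)$, then
$\Theta_{w_k}$ extends over $I_k$, and $\nu_{w_k}$ is constant along $I_k$.
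This is a contradiction, and the Claim follows. \qed

\smallskip
Choose $z_k\in L_k$ with $h(z_k)=1/k$. For integers $1/c<j<k$ let $L_{k,j}$ be
the component of $L_k\cap\{h\le1/j\}$ containing $z_k$. By the boundary bumping
theorem it meets $\{h=1/j\}$. Pass to a subsequence of the indices $k$ along
which, for each $j$, the continua $L_{k,j}$ converge in the Hausdorff metric to
a continuum $Y_j$. These limits decrease with $j$, and $Y=\bigcap_j Y_j$ is a
continuum in $\{h=0\}=\hX$.

Let $y\in Y$ and fix $j$. There are points $w_k\in L_{k,j}$ converging to $y$.
By the Claim, $y\in\bd(X)$, and the segments $I_k$ meet the unbounded connected
sets $L_{k,j}\cup\{h\ge1/j\}$. They shrink to $f(y)\in\hX$, so for large $k$
they miss $\{h\ge1/j\}$ and meet $L_{k,j}$. Therefore $f(y)\in Y_j$. Since $j$
was arbitrary, $f(Y)\subset Y\subset\bd(X)$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
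Let $X$ be a non-separating continuum, and let $f:\C\to\C$ be a map which does
not increase a measure near $X$. Suppose that $f(\bd(X))\subset X$, or that $f$
strongly scrambles the boundary of $X$. Then $f$ has a fixed point in $X$.
\end{thm}

\begin{proof}
Otherwise, by Theorem~\ref{reduce}, $X$ contains a nowhere dense invariant
continuum $Y$. By Theorem~\ref{trap} it is thinly trapped. By
Theorem~\ref{index} there is a fixed point in $T(Y)\subset X$.
\end{proof}

In the case $f(\bd(X))\subset X$ the proof uses the measure only near $\bd(X)$.
So if $Y$ is any continuum with $f(Y)\subset T(Y)$, and $f$ does not increase a
measure near $Y$, then $f$ has a fixed point in $T(Y)$.

\section{Applications}\label{appl}

For Lipschitz maps the hypothesis of Theorem~\ref{main} can be read off from
the Jacobian. By the area formula, the area of $f(E)$ is at most
$\int_E|\det Df|$. This gives the following.

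\begin{cor}\label{lip}
Suppose that $f$ is Lipschitz near a non-separating continuum $X$, with
$|\det Df|\le1$ almost everywhere there. If $X$ is invariant, or $f$ strongly
scrambles its boundary, then $f$ has a fixed point in $X$.
\end{cor}

The Jacobian is allowed to vanish and to change sign. For smooth maps it is
enough to have contraction of area on average.

\begin{cor}\label{smooth}
Let $f$ be a $C^1$ map and let $X$ be an invariant non-separating continuum. If
$\int\log|\det Df|\,d\lambda<0$ for every invariant probability measure
$\lambda$ on $\bd(X)$, then $f$ has a fixed point in $X$.
\end{cor}

\begin{proof}
Suppose not, and let $Y\subset\bd(X)$ be the invariant continuum given by
Theorem~\ref{reduce}. Put $J_k=|\det Df^k|$, with $J_0=1$. If for each $m$
there were a point $y_m\in Y$ with $J_m(y_m)\ge1$, we could take a weak limit
$\lambda$ of the uniform measures on the orbit segments
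$y_m,\dots,f^{m-1}(y_m)$. It is invariant, and $\int\log J_1\,d\lambda\ge0$
because $\log J_1$ is upper semicontinuous. Hence for some $m$ we have $J_m<1$
on $Y$, and so on a bounded neighborhood $V$ of $Y$.

Let $\mu$ be a finite measure with positive density, equal to
$J_0+\dots+J_{m-1}$ on $V\cup f(V)$. For compact $E\subset V$, the chain rule
and the area formula give
\[
\mu(f(E))\le\int_E(J_1+\dots+J_m)\le\mu(E).
\]
Theorems~\ref{trap} and~\ref{index} yield a fixed point in $T(Y)\subset X$.
\end{proof}

Theorem~\ref{index} computes the index and does not merely show that it is
non-zero. This makes it possible to treat separating continua.

\begin{thm}\label{lef}
Let $Y$ be a nowhere dense invariant continuum with finitely many complementary
domains, and suppose that $f$ does not increase a measure near $Y$. Let $f^*$
be the induced endomorphism of the \v Cech group $\check H^1(Y;\mathbb Q)$. If
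the Lefschetz number $1-\mathrm{tr}\,f^*$ is not zero, then $f$ has a fixed
point in $Y$.
\end{thm}

\begin{proof}
Assume that there are no fixed points in $Y$. Let $U_1,\dots,U_m$ be the
bounded complementary domains, and pick $p_j\in U_j$. Let $S_0$ be a level
curve of $Y$. Let $S_j\subset U_j$ be a positively oriented simple closed curve
around $p_j$ whose image under $\iota_j(z)=1/(z-p_j)$ is a level curve of
$\iota_j(Y)$. Take all these curves very close to $Y$. There are no fixed
points in the region between them, so Theorems~\ref{trap} and~\ref{index} give
\[
\sum_{j=1}^m\ind{f}{S_j}=\ind{f}{S_0}=1.
\]

The classes of the maps $z\mapsto z-p_j$ form a basis of
$\check H^1(Y;\mathbb Q)$. In this basis the $j$-th diagonal entry $a_j$ of
$f^*$ is the winding number of $f(S_j)$ about $p_j$. The map
$f_j=\iota_j\circ f\circ\iota_j^{-1}$ is defined on a compact neighborhood of
$\iota_j(Y)$, and we extend it to the plane. It does not increase the
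transported measure near $\iota_j(Y)$. Hence its outer index there is $1$. On
the other hand,
\[
f_j(\iota_j(z))-\iota_j(z)=\frac{z-f(z)}{(f(z)-p_j)(z-p_j)},
\]
and $\iota_j$ reverses the orientation of $S_j$. So this outer index equals
$1+a_j-\ind{f}{S_j}$. Thus $\ind{f}{S_j}=a_j$ for all $j$, and
$\mathrm{tr}\,f^*=1$.
\end{proof}

In Theorem~\ref{lef} the assumption on the measure cannot be dropped, even for
diffeomorphisms. Let $Y$ consist of two periodic orbits of a smooth plane flow
and one orbit spiraling from the first to the second. For small $t>0$ the
time-$t$ map has no fixed points in $Y$. It is homotopic to the identity on
$Y$, and $Y$ has two bounded complementary domains, so the Lefschetz number is
$-1$.

If $Y$ as in Theorem~\ref{lef} contains no periodic points, the theorem applied
to the iterates gives $\mathrm{tr}\,(f^*)^k=1$ for all $k\ge1$. Then $1$ is a
simple eigenvalue of $f^*$ and all other eigenvalues vanish. In particular, if
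$f|_Y$ is a homeomorphism of $Y$, then $Y$ has exactly two complementary
domains. Compare Koropecki's theorem \cite{koro10} on aperiodic continua of
non-wandering surface homeomorphisms.

Finally we return to arbitrary maps. For a compact set $V_0$ let $\Lambda(V_0)$
be the set of points $z_0\in\C$ for which there are $z_1,z_2,\ldots\in V_0$
with $f(z_{k+1})=z_k$ for all $k\ge0$. This is the \emph{unstable set} of $f$
in $V_0$.

\begin{thm}\label{unst}
Suppose that a map $f$ has no fixed points in an invariant non-separating
continuum $X$. Then there is an invariant continuum $Y\subset\bd(X)$ such that
$\Lambda(V_0)$ has non-empty interior for every compact neighborhood $V_0$ of
$Y$.
\end{thm}

\begin{proof}
Take $Y$ from Theorem~\ref{reduce}, and suppose that $\Lambda=\Lambda(V_0)$ has
empty interior. For $n\ge1$ let $\Lambda_n$ be the set of points $f^n(x)$ with
$x,\dots,f^{n-1}(x)\in V_0$. These compact sets decrease, and by compactness
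their intersection is $\Lambda$. Given $\da>0$, choose an open neighborhood $O$
of the nowhere dense compact set $Y\cup\Lambda$ which contains no open disk of
radius $\da$. Choose $n$ with $\Lambda_n\subset O$.

Let $N$ be the set of points whose orbit, up to and including its first point
outside $V_0$, lies in $O$. Then $Y\subset N\subset O$ and
$f(N\cap V_0)\subset N$. The complement of $N$ is the union over $0\le k<n$ of
the closed sets
\[
\{x: x,\dots,f^{k-1}(x)\in V_0,\ f^k(x)\notin O\},
\]
so $N$ is open. Thus $Y$ is thinly trapped, with $V=\Int(V_0)$ and $g=f$.
Theorem~\ref{index} gives a fixed point in $T(Y)\subset X$, a contradiction.
\end{proof}

Suppose that $f(V_0)\subset\Int(V_0)$ for a compact set $V_0$. Then
$\Lambda(V_0)$ is the attractor $\bigcap_n f^n(V_0)$, and we obtain the
following.

\begin{cor}
If an attractor of a map $f:\C\to\C$ has empty interior, then every invariant
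non-separating continuum in it contains a fixed point.
\end{cor}

\end{document}
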